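\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bC}{{\bf C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cX}{{\cal X}}
\newcommand{\hook}{\rightharpoonup}

\begin{document}

\title{Compact extremally Ricci-pinched $G_{2}$-manifolds which are not locally homogeneous}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article uses co-associative fibrations, and their description by submanifolds of a space of indefinite signature, to construct compact manifolds on which a curvature inequality of Bryant becomes an equality. We begin with the setting. A {\it closed $G_{2}$-structure} on a $7$-manifold $M$ is a closed $3$-form $\phi$ which is equivalent at each point to the model written down in Section 2. It determines a metric $g$ and an orientation, and its {\it torsion} is the $2$-form $\tau$ defined by $d*\phi=\tau\wedge\phi$. The scalar curvature is $-\frac12\vert\tau\vert^{2}$. Bryant \cite{kn:Br} proved that when $M$ is compact the trace-free Ricci tensor satisfies
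$$ \int_{M}\vert {\rm Ric}^{0}\vert^{2}\geq \frac{4}{21}\int_{M}{\rm Scal}^{2}, $$
with equality exactly when
\begin{equation}\label{erp}
d\tau=\frac16\vert\tau\vert^{2}\phi+\frac16 *(\tau\wedge\tau).
\end{equation}
Solutions of (\ref{erp}) with $\tau\neq0$ are called {\it extremally Ricci-pinched}, or ERP. They are the compact closed $G_{2}$-structures with torsion that come nearest to being Einstein. The equation is overdetermined and compact solutions have been hard to find, so that two basic questions have remained open.
\begin{enumerate}
\item Is every compact ERP manifold locally homogeneous?
\item Are the compact ERP manifolds modelled, up to scale, on finitely many simply connected ones?
\end{enumerate}
We show that the answer to both is no.

\begin{thm}
There is a sequence of compact ERP manifolds $M_{k}$, indexed by an infinite set of integers $k$, with the following properties.
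\begin{enumerate}
\item $M_{k}$ is a flat $T^{4}$-bundle, with co-associative fibres, over a closed $3$-manifold which admits a hyperbolic metric. The monodromy embeds the fundamental group of the base in $SL(4,\bZ)$, with image Zariski dense in $SL(4,\bR)$.
\item The identity component of the isometry group of the universal cover $\tilde M_{k}$ is the group $\bR^{4}$ of translations along the fibres. In particular the metric on $M_{k}$ is not locally homogeneous.
\item The Riemannian manifolds $\tilde M_{k}$ fall into infinitely many homothety classes.
\end{enumerate}
\end{thm}

The same construction gives a compact ERP manifold fibred over a graph manifold which carries none of Thurston's geometries (see 5.1).

The point of view comes from Donaldson \cite{kn:D}. He encodes a co-associative fibration by a flat bundle over the base, formed from the second cohomology of the fibres, together with a {\it positive section}: one whose derivative spans a maximal positive subspace for the cup product. The differential equations on the total space then become a condition on the mean curvature of the section. This separates the search for compact solutions into a problem about monodromy and an elliptic problem in three dimensions. In the torsion-free case, which is the one he studies, a compact base forces singular fibres. In our case no singular fibres are needed, and the elliptic problem can be solved as soon as there is an invariant Lipschitz graph of the right kind. The difficulty is to find monodromy which preserves both such a graph and an integer lattice. We obtain it from a reflection group in $O(3,3)$ with the combinatorics of a cube, whose parameters are chosen by solving a Pell equation.

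The first ERP structure was Bryant's homogeneous example \cite{kn:Br}, and Cleyton and Ivanov \cite{kn:CI} conjectured that it was the only local model for compact ones. Kath and Lauret \cite{kn:KL} and Ball \cite{kn:Ba} found compact examples with other homogeneous models. There are just five homogeneous models up to scale \cite{kn:LN}, \cite{kn:Ba}, and Kennon \cite{kn:Ke} records, in September 2026, that all known compact examples are locally homogeneous. The work closest to ours is that of Ball \cite{kn:Ba}. Building on Baraglia's treatment of torus fibrations \cite{kn:B}, he showed that maximal submanifolds of a quadric in $\bR^{3,3}$ give ERP structures, and he used this to find complete, non-compact, inhomogeneous examples. Proposition 1 below is his. For the analysis we quote the solution of the asymptotic Plateau problem by Seppi, Smith and Toulisse \cite{kn:SST}. The use of reflection groups to get actions on such quadrics is due to Danciger, Gu\'eritaud and Kassel \cite{kn:DGK} and Lee and Marquis \cite{kn:LM}, and the use of integral Cartan matrices to get subgroups of arithmetic groups goes back to Vinberg and Kac \cite{kn:VK}. What we add is the integral monodromy of Section 3 and its consequences in Sections 4 and 5.1.

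\section{Torus fibrations and positive sections}

We first fix some linear algebra. Let $V=\bR^{4}$, with volume form $\mu=dx_{0}dx_{1}dx_{2}dx_{3}$, and let $\cH=\Lambda^{2}V^{*}$. This is the second cohomology of the torus $V/\bZ^{4}$. The formula
$$ \alpha\wedge\beta=2(\alpha,\beta)\mu $$
defines a symmetric form of signature $(3,3)$ on $\cH$, and the homomorphism $SL(V)\rightarrow SO(\cH)$ is an isogeny with kernel $\pm1$. A vector $v$ is {\it positive} if $(v,v)>0$, and a subspace is positive if all its non-zero vectors are. Write $\cX$ for the space of Euclidean metrics on $V$ with volume form $\mu$. Taking self-dual forms identifies $\cX$ with the space of positive $3$-planes in $\cH$. The orthogonal complement of such a plane consists of the anti-self-dual forms.

The standard metric corresponds to the plane with orthonormal basis
$$ \eta_{1}=dx_{0}dx_{1}+dx_{2}dx_{3},\ \ \eta_{2}=dx_{0}dx_{2}-dx_{1}dx_{3},\ \ \eta_{3}=-dx_{0}dx_{3}-dx_{1}dx_{2}. $$
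If $e^{1},e^{2},e^{3}$ is the standard coframe on $\bR^{3}$, the model $3$-form on $\bR^{3}\oplus V$ and its Hodge dual are
\begin{equation}\label{model}
\phi=e^{123}+\sum_{i}e^{i}\wedge\eta_{i},\qquad *\phi=\mu+\sum_{\rm cyclic}e^{j}\wedge e^{k}\wedge\eta_{i}.
\end{equation}
The metric is the standard one and the orientation is $e^{123}\wedge\mu$. Since $SO(4)$ acts on the self-dual forms through all of $SO(3)$, every positive $3$-plane has a unique orientation whose oriented orthonormal bases lie in the $SL(V)$-orbit of $(\eta_{1},\eta_{2},\eta_{3})$. We always use this orientation.

Now let $Y\subset\cH$ be a $3$-dimensional submanifold with positive tangent spaces. It inherits a Riemannian metric $g_{Y}$ and an orientation, and it has a Gauss map
$$ \Theta:Y\rightarrow\cX,\qquad \Theta(y)=T_{y}Y. $$
The inclusion $h:Y\rightarrow\cH$ can be regarded as a $2$-form on $Y\times V$, constant in the $V$ directions. Put
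\begin{equation}\label{phi}
\phi={\rm vol}_{Y}+dh.
\end{equation}
In an oriented orthonormal coframe on $Y$ we have $dh=\sum e^{i}\wedge\omega_{i}$, where the $\omega_{i}$ form an oriented orthonormal basis of $T_{y}Y$. So $\phi$ has the shape (\ref{model}) at each point. It is a closed $G_{2}$-structure, the fibres $\{y\}\times V$ are co-associative, and the metric is the orthogonal sum
$$ g=g_{Y}+\Theta(y). $$
It is invariant under translations of $V$, and under any element of $SL(V)$ which preserves $Y$, acting on both factors.

Let $\cQ$ be the quadric $\{v\in\cH:(v,v)=-1\}$. We say that $Y$ is {\it maximal in $\cQ$} if it lies in $\cQ$ and its mean curvature as a submanifold of $\cQ$ vanishes.

\begin{prop}[Ball \cite{kn:Ba}]
If $Y$ is maximal in $\cQ$ then the form (\ref{phi}) is ERP, with $\tau=3h$. Its Ricci tensor is $-3g_{Y}$.
\end{prop}

We include the calculation. The mean curvature vector of $Y$ in $\cH$ is $\Delta h$, where $\Delta={\rm div}\,{\rm grad}$ acts on the components of $h$. By hypothesis this is a multiple of $h$. Differentiating $(h,dh)=0$ gives $(h,\Delta h)=-3$, so $\Delta h=3h$. By (\ref{model}) we have $*\phi=\mu+*_{Y}dh$, and therefore
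$$ d*\phi=\Delta h\wedge{\rm vol}_{Y}=3h\wedge{\rm vol}_{Y}. $$
Since $h$ is orthogonal to the $\omega_{i}$, we have $h\wedge\phi=h\wedge{\rm vol}_{Y}$, and so $\tau=3h$. The form $h$ is anti-self-dual on each fibre with $h\wedge h=-2\mu$. Thus $\vert\tau\vert^{2}=18$ and $*(\tau\wedge\tau)=-18\,{\rm vol}_{Y}$. The right hand side of (\ref{erp}) is then $3\phi-3\,{\rm vol}_{Y}=3\,dh$, which is $d\tau$.

For the last statement we use Bryant's formula \cite{kn:Br}, valid for any closed $G_{2}$-structure:
$$ {\rm Ric}=\frac14\vert\tau\vert^{2}g-\frac14\, j\left(d\tau-\frac12*(\tau\wedge\tau)\right). $$
Here $j(\gamma)(v,w)=*\left((v\hook\phi)\wedge(w\hook\phi)\wedge\gamma\right)$. In our case the argument of $j$ is $3\phi+6\,{\rm vol}_{Y}$. From (\ref{model}) we find $j(\phi)=6g$ and $j({\rm vol}_{Y})=2g_{Y}$, which gives ${\rm Ric}=-3g_{Y}$.

\subsection{From Lipschitz graphs to maximal sections}

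Fix an orthogonal splitting $\cH=H^{+}\oplus H^{-}$ into a positive and a negative $3$-plane. For $v=(y,z)$ we write $(v,v)=\vert y\vert^{2}-\vert z\vert^{2}$. A null ray is spanned by a unique pair $(\theta,\hat\theta)$ of unit vectors, so the null rays form a product $S^{2}\times S^{2}$. The {\it limit set} of a subset of $\cH$ is the set of limits of the rays through its divergent sequences. The analytical result we need is the following case of the main theorem of \cite{kn:SST}.

\begin{prop}[Seppi, Smith, Toulisse]
Let $\lambda:S^{2}\rightarrow S^{2}$ be a $1$-Lipschitz map whose image contains no pair of antipodal points. Then there is a unique connected complete $3$-dimensional submanifold $Y$, with positive tangent spaces and maximal in $\cQ$, whose limit set is the graph of $\lambda$. It is diffeomorphic to $\bR^{3}$.
\end{prop}

This allows us to start from a very rough kind of positive section.

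\begin{defn}
An {\em admissible graph} is a subset $Z\subset\cH$ such that
\begin{itemize}
\item $Z$ is the graph of a $1$-Lipschitz map $F:H^{+}\rightarrow H^{-}$;
\item on $Z$ the function $(v,v)$ is negative and bounded;
\item $Z$ spans $\cH$.
\end{itemize}
\end{defn}

\begin{prop}
Let $\Gamma\subset SL(4,\bZ)$ be a torsion-free subgroup which acts properly discontinuously and cocompactly on an admissible graph $Z$. Then $\Gamma$ acts freely, properly discontinuously and cocompactly on a submanifold $Y\cong\bR^{3}$ which is maximal in $\cQ$. Consequently
$$ M=(Y\times V)/(\bZ^{4}\rtimes\Gamma) $$
is a compact ERP manifold, fibred by co-associative tori over $B=Y/\Gamma$.
\end{prop}

The Lipschitz condition says that $(v-v',v-v')\geq0$ for $v,v'\in Z$. Hence
\begin{equation}\label{neg}
2(v,v')\leq(v,v)+(v',v')<0.
\end{equation}
Since $(v,v)$ is bounded on $Z$, the limit set $\Lambda$ of $Z$ consists of null rays. Since $F$ is defined on all of $H^{+}$, every $\theta\in S^{2}$ occurs as the first component of some point $(\theta,\hat\theta)$ of $\Lambda$. Passing to the limit in (\ref{neg}), any two points of $\Lambda$ satisfy
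$$ \theta\cdot\theta'\leq\hat\theta\cdot\hat\theta'. $$
This says that $\Lambda$ is the graph of a $1$-Lipschitz map $S^{2}\rightarrow S^{2}$.

Suppose that $\hat\theta'=-\hat\theta$ for two points of $\Lambda$. The inequality forces $\theta'=-\theta$, so there is a null vector $\xi$ such that both $\xi$ and $-\xi$ span limit rays. By (\ref{neg}) every $v\in Z$ has $(v,\xi)\leq0$ and $(v,-\xi)\leq0$. This is impossible, because $Z$ spans $\cH$. So Proposition 2 applies and provides $Y$. The set $\Lambda$ is $\Gamma$-invariant, and by uniqueness $Y$ is too.

The discrete group $\Gamma$ acts properly on $\cX$ and the Gauss map is equivariant, so $\Gamma$ acts properly on $Y$. Being torsion-free, it acts freely on both $Y$ and $Z$. Now $Y/\Gamma$ and $Z/\Gamma$ are aspherical $3$-manifolds with the same fundamental group, and the second is closed. Therefore $H_{3}(Y/\Gamma;\bZ/2)\neq0$ and $Y/\Gamma$ is closed. The last assertion follows from Proposition 1.

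\subsection{Isometries}

We next show that the symmetries of these metrics are controlled by the monodromy.

\begin{lem}
Let $Y,Y'$ be connected and maximal in $\cQ$. Any isometry from $Y\times V$ to $Y'\times V$ has the form
$$ (y,x)\mapsto(f(y),Ax+c), $$
where $f:Y\rightarrow Y'$ is an isometry, $c\in V$ and $A$ is a linear map of determinant $\pm1$ which carries the metric $\Theta(y)$ to $\Theta'(f(y))$ for every $y$.
\end{lem}

By Proposition 1 the tangent spaces to the two factors are the eigenspaces of the Ricci tensor. So an isometry preserves the two foliations, and is a product of maps of the factors. The map on $V$ is an isometry between two Euclidean metrics with volume form $\mu$, so it is affine with determinant $\pm1$. The other statements are then immediate.

\begin{prop}
In the situation of Proposition 3, suppose that $\Gamma$ is Zariski dense in $SL(V)$. Let $G$ be the group of isometries of $Y\times V$ which preserve $Y\times\{0\}$. Then $G$ is discrete and contains $\Gamma$ with finite index. The identity component of the full isometry group is $V$.
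\end{prop}

By Lemma 1 the full isometry group is $V\rtimes G$, and $G$ is a Lie group of pairs $(f,A)$ acting properly on $Y$. Its dimension is at most $\dim{\rm Isom}(Y)+\dim O(4)\leq12$, because the elements with $f=1$ preserve a Euclidean metric on $V$.

The map $(f,A)\mapsto A$ sends the Lie algebra of $G$ to a subspace of $\mathfrak{sl}(V)$ which is invariant under conjugation by $\Gamma$. By Zariski density this subspace is an ideal. Since $\mathfrak{sl}(V)$ is simple and has dimension $15$, the ideal is zero. So the identity component of $G$ consists of pairs $(f,1)$, and these satisfy $\Theta\circ f=\Theta$.

Now $\Theta$ is an immersion. Indeed its derivative is the second fundamental form $II$ of $Y$ in $\cH$, and $(II(\xi,\xi),h)=-(\xi,\xi)$ is non-zero for every non-zero tangent vector $\xi$. It follows that the identity component of $G$ is trivial. Finally, $G$ acts properly on $Y$ and its subgroup $\Gamma$ acts cocompactly, so the index is finite.

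\section{Reflection groups}

We now construct the monodromy. For $\epsilon\in\{0,1\}$ and an integer $k\geq3$ let
\begin{equation}\label{N}
N=\left(\begin{array}{ccc}3&1&0\\0&3&1\\ \epsilon&0&k\end{array}\right).
\end{equation}
Take a real vector space with a basis $\alpha_{1},\alpha_{2},\alpha_{3},\beta_{1},\beta_{2},\beta_{3}$, whose members we call {\it roots}, and define a symmetric form by
$$ (\alpha_{i},\alpha_{j})=(\beta_{i},\beta_{j})=2\delta_{ij},\qquad(\alpha_{i},\beta_{j})=-N_{ij}. $$
Each root $\rho$ defines a reflection $v\mapsto v-(v,\rho)\rho$. Write $a_{i}$ and $b_{i}$ for the reflections in $\alpha_{i}$ and $\beta_{i}$. They give a representation of the Coxeter group $W$ with the following relations.
\begin{itemize}
\item The products $a_{i}b_{i}$ have infinite order.
\item The products $a_{1}b_{2}$ and $a_{2}b_{3}$ have order $3$, and so does $a_{3}b_{1}$ when $\epsilon=1$.
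\item All other pairs of generators commute.
\end{itemize}
We think of the generators as the faces of a cube, with $a_{i}$ opposite $b_{i}$. The abstract group $W$ does not depend on $k$, but the representation does.

\subsection{Integrality}

The group $W$ preserves the lattice spanned by the roots. To get a torus bundle we need more: the form has to be equivalent over $\bQ$ to the wedge product form on $\Lambda^{2}\bQ^{4}$.

\begin{lem}
Suppose that there is an invertible rational $3\times3$ matrix $P$ with
\begin{equation}\label{P}
P^{T}P=N^{T}N-4I.
\end{equation}
Then the rational span of the roots is isometric to $\Lambda^{2}(\bQ^{4})^{*}\subset\cH$.
\end{lem}

The vectors $\beta'_{j}=\beta_{j}+\frac12\sum_{i}N_{ij}\alpha_{i}$ are orthogonal to the $\alpha_{i}$. Their Gram matrix is $2I-\frac12N^{T}N=-\frac12P^{T}P$. So the form is non-degenerate, and the three vectors $\beta'_{j}+\frac12\sum_{i}P_{ij}\alpha_{i}$ span a totally isotropic rational subspace. A non-degenerate rational form of dimension $6$ with such a subspace is a sum of three hyperbolic planes. The same description applies to the wedge product form, and the lemma follows.

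\begin{lem}
If $\epsilon=1$, equation (\ref{P}) has an invertible rational solution for infinitely many integers $k\geq3$, beginning with $k=6,141,3246$.
\end{lem}

The columns of $P$ have to be independent vectors $p_{1},p_{2},p_{3}\in\bQ^{3}$ with Gram matrix
$$ N^{T}N-4I=\left(\begin{array}{ccc}6&3&k\\3&6&3\\k&3&k^{2}-3\end{array}\right). $$
Take $p_{1}=(2,1,1)$ and $p_{2}=(1,2,-1)$, which are both orthogonal to $(-1,1,1)$, and put
$$ p_{3}=\frac{2k-3}{9}\,p_{1}+\frac{6-k}{9}\,p_{2}+3r\,(-1,1,1). $$
Then $p_{3}\cdot p_{1}=k$ and $p_{3}\cdot p_{2}=3$, while $\vert p_{3}\vert^{2}=\frac19(2k^{2}-6k+18)+27r^{2}$. This equals $k^{2}-3$ exactly when
$$ t^{2}-21r^{2}=4,\qquad\mbox{where }\ t=\frac{7k+3}{9}. $$
The equation has positive integer solutions $(t_{j},r_{j})$, for $j\geq1$, given by
$$ \frac{t_{j}+r_{j}\sqrt{21}}{2}=\left(\frac{5+\sqrt{21}}{2}\right)^{j}. $$
We have $t_{0}=2$, $t_{1}=5$ and $t_{j+1}=5t_{j}-t_{j-1}$, so $t_{j}\equiv5\ ({\rm mod}\ 7)$ for odd $j$. For these $j$ the number $k=(9t_{j}-3)/7$ is an integer. The three vectors are independent because $r_{j}\neq0$. For example, $j=1$ gives $k=6$ and $p_{3}=(-1,4,4)$.

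\

For the rest of this section we assume that (\ref{P}) has an invertible rational solution, and we use Lemma 2 to regard the roots as a rational basis of $\cH$.

\subsection{An invariant graph}

\begin{prop}
The representation of $W$ on $\cH$ is faithful, and $W$ acts properly discontinuously and cocompactly on an admissible graph.
\end{prop}

The graph will be a copy of the Davis complex of $W$. Let $x$ be the sum of the six roots. Every row and column of $N$ has sum at least $3$, so $(x,\rho)<0$ for each root $\rho$, and hence $(x,x)<0$. Reflection in $\rho$ moves $x$ by a positive multiple of $\rho$.

A set $T$ of generators spans a finite subgroup $W_{T}$ exactly when it contains no pair $a_{i},b_{i}$. There are eight maximal such sets, one for each corner of the cube. Each has type $A_{1}\times A_{1}\times A_{1}$ or $A_{2}\times A_{1}$, and its roots span a positive $3$-plane. The convex hull of $W_{T}x$ is then a rectangular box or a hexagonal prism, lying in a translate of that plane. Its tangent cone at $x$ is generated by the roots of $T$.

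The {\it Davis complex} $\Sigma$ is assembled from copies of these polytopes and their faces, one for each coset $wW_{T}$ \cite{kn:Da}. It is a connected, complete, piecewise Euclidean complex. The group $W$ acts on it properly discontinuously and cocompactly, and simply transitively on its vertices. The link of a vertex is the boundary of an octahedron, so $\Sigma$ is a $3$-manifold. By construction there is an equivariant map
$$ \iota:\Sigma\rightarrow\cH $$
which takes the cell of $wW_{T}$ isometrically onto the convex hull of $wW_{T}x$. We show in three steps that $\iota$ is an embedding onto an admissible graph.

\

{\bf Step 1.} {\it Two distinct points in the star of a vertex have images which differ by a positive vector.}

By equivariance we need only consider the vertex which maps to $x$. For a real number $z$ write $z^{\pm}=\max(\pm z,0)$. The eight tangent cones at this vertex are parametrised, octant by octant, by
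$$ \kappa(z)=\sum_{i}z_{i}^{+}\alpha_{i}+\sum_{j}\frac{2}{N_{jj}}\,z_{j}^{-}\beta_{j},\qquad z\in\bR^{3}. $$
Let $H_{0}$ be the positive plane spanned by the $\alpha_{i}$. The orthogonal projection of $\beta_{j}$ to $H_{0}$ is $-\frac12\sum_{i}N_{ij}\alpha_{i}$. So the projection of $\kappa(z)$ has co-ordinates
$$ z_{i}-\sum_{j\neq i}\frac{N_{ij}}{N_{jj}}\,z_{j}^{-}. $$
By (\ref{N}), this map differs from the identity by a map with Lipschitz constant at most $1/3$ in the supremum norm. It is therefore a homeomorphism of $\bR^{3}$.

Thus $\kappa$ is injective, and its image is the graph of a continuous piecewise linear map $H_{0}\rightarrow H_{0}^{\perp}$. Each of the eight linear pieces has norm less than $1$, since its graph is a positive plane. Subdividing a segment in $H_{0}$, we see that the whole map is a strict contraction. This says that distinct points of the image of $\kappa$ differ by a positive vector. Each cell at the vertex lies in its tangent cone, so the claim follows.

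\

{\bf Step 2.} {\it The map $\iota$ is an embedding onto the graph of a $1$-Lipschitz map.}

Let $\pi:\cH\rightarrow H^{+}$ be the orthogonal projection. The open stars of the vertices cover $\Sigma$, and by Step 1 the map $\pi\circ\iota$ is injective on each of them. By invariance of domain it is a local homeomorphism. It does not decrease the lengths of paths, because $\vert\pi(v)\vert^{2}\geq(v,v)$. Since $\Sigma$ is complete, segments in $H^{+}$ can be lifted to $\Sigma$, so $\pi\circ\iota$ is a covering map and hence a homeomorphism. Therefore $Z=\iota(\Sigma)$ is the graph of a map $F:H^{+}\rightarrow H^{-}$. By Step 1 again $F$ is locally $1$-Lipschitz, and so it is $1$-Lipschitz.

\

{\bf Step 3.} {\it The graph $Z$ is admissible.}

Each cell lies in a translate of a positive plane, so the function $(v,v)$ is convex on it. At the vertices the function takes the value $(x,x)<0$. Hence it is negative on $Z$, and it is bounded by cocompactness. The span of $Z$ contains the differences between $x$ and its six reflections, so it contains all the roots.

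\

Finally, the representation is faithful because $\iota$ is injective and $W$ acts freely on the vertices of $\Sigma$. This completes the proof of Proposition 5.

\subsection{The Zariski closure}

Statements like the next one are familiar for the standard representations of Coxeter groups \cite{kn:BH}. In our case there is a short direct argument.

\begin{lem}
The Lie algebra $\mathfrak l$ of the Zariski closure of $W$ is the whole of $\mathfrak{so}(\cH)$.
\end{lem}

Identify $\mathfrak{so}(\cH)$ with $\Lambda^{2}\cH$. For a non-null vector $v$ put
$$ U(v)=\{u\in\cH: v\wedge u\in\mathfrak l\}. $$
This is a subspace containing $v$, and $wU(v)=U(wv)$ for $w\in W$. If $u,u'\in U(v)$ are orthogonal to $v$, the bracket of $v\wedge u$ and $v\wedge u'$ is $\pm(v,v)\,u\wedge u'$. Hence $\Lambda^{2}U(v)\subset\mathfrak l$. It follows that $U(v')=U(v)$ for every non-null $v'\in U(v)$.

The roots $\alpha_{1},\beta_{1}$ span a Lorentzian plane. The element $a_{1}b_{1}$ acts on this plane with trace $7$, and trivially on its orthogonal complement. So the Zariski closure of the group it generates has Lie algebra spanned by $\alpha_{1}\wedge\beta_{1}$. Thus $U(\alpha_{1})=U(\beta_{1})$, and we call this space $U$.

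Each of the six generators sends at least one of $\alpha_{1},\beta_{1}$ to plus or minus itself. So $U$ is $W$-invariant. An invariant subspace which contains a root contains every root not orthogonal to it. In the chain
$$ \beta_{1},\ \alpha_{1},\ \beta_{2},\ \alpha_{2},\ \beta_{3},\ \alpha_{3} $$
no two consecutive roots are orthogonal. Hence $U=\cH$ and $\mathfrak l=\Lambda^{2}\cH$.

\section{The compact examples}

We can now assemble the pieces.

\begin{prop}
Suppose that (\ref{P}) has an invertible rational solution. Then there is a torsion-free subgroup $\Gamma\subset SL(4,\bZ)$, Zariski dense in $SL(V)$, which maps isomorphically onto a subgroup of finite index in $W$ and satisfies the hypothesis of Proposition 3. The resulting compact ERP manifold is not locally homogeneous.
\end{prop}

Let $O_{\bZ}$ be the group of isometries of the lattice $\Lambda^{2}(\bZ^{4})^{*}\subset\cH$. This lattice is commensurable with the one spanned by the roots, so $W\cap O_{\bZ}$ has finite index in $W$. An isogeny defined over $\bQ$ takes arithmetic groups to arithmetic groups \cite{kn:Bo}, so the image of $SL(4,\bZ)$ has finite index in $O_{\bZ}$. The same is true for the congruence subgroup of level $3$. This subgroup is torsion-free, and so maps injectively to $O_{\bZ}$.

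Let $\Gamma$ consist of those elements of the congruence subgroup whose image lies in $W$. Then $\Gamma$ maps isomorphically onto a subgroup of finite index in $W$. By Proposition 5 it acts properly discontinuously and cocompactly on an admissible graph. By Lemma 4 its Zariski closure has Lie algebra $\mathfrak{sl}(V)$, so it is Zariski dense.

Proposition 3 now gives a compact ERP manifold $M$, with universal cover $Y\times V$. By Proposition 4 the orbits of the isometry group of $Y\times V$ have dimension $4$. A complete, simply connected, locally homogeneous Riemannian manifold is homogeneous \cite{kn:Si}, so $M$ is not locally homogeneous.

\

To prove Theorem 1 we take $\epsilon=1$ and let $k$ run through the values given by Lemma 3. Write $\Gamma_{k}$ and $M_{k}$ for the group and the manifold obtained from Proposition 6, and $G_{k}$ for the group of Proposition 4.

In this case $W$ is the group generated by reflections in the faces of a {\it Lambert cube}. This is a compact cube in hyperbolic $3$-space with dihedral angle $\pi/3$ along three disjoint edges, one in each direction, and right angles along the others. It exists by Andreev's theorem \cite{kn:A}. So $\Gamma_{k}$ is isomorphic to the fundamental group of a closed hyperbolic $3$-manifold. The base of $M_{k}$ is a closed $3$-manifold covered by $\bR^{3}$ with this fundamental group, so it admits a hyperbolic metric \cite{kn:GMT}. This proves the first item of the theorem. The second is Proposition 4.

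For the third item we compare the two actions of $\Gamma_{k}$. For $\gamma\neq1$ let $\ell(\gamma)$ be its translation length in hyperbolic space, and let $R(\gamma)$ be its spectral radius on $\cH$. Put
$$ L_{k}=\sup_{\gamma\in\Gamma_{k},\ \gamma\neq1}\ \frac{\log R(\gamma)}{\ell(\gamma)}. $$
This number is finite. Indeed the logarithm of the norm of $\gamma^{n}$ is bounded by a constant times its word length, and word length is comparable to hyperbolic displacement. The ratio does not change when $\gamma$ is replaced by a power, so $L_{k}$ can be computed in any subgroup of finite index.

Now consider the element $a_{3}b_{3}\in W$, some power of which lies in $\Gamma_{k}$. Its translation length is twice the distance between two opposite faces of the Lambert cube, which does not depend on $k$. Its spectral radius $R$ satisfies $R+R^{-1}=k^{2}-2$. Hence
\begin{equation}\label{L}
L_{k}\rightarrow\infty\qquad\mbox{as }k\rightarrow\infty.
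\end{equation}

Suppose that $\tilde M_{k}$ and $\tilde M_{k'}$ are homothetic. Both have scalar curvature $-9$, so they are isometric. By Lemma 1, after composing with a translation, the isometry is given by a pair $(f,A)$, and it conjugates $G_{k}$ to $G_{k'}$. By Proposition 4 the groups $A\Gamma_{k}A^{-1}$ and $\Gamma_{k'}$ have a common subgroup of finite index. Conjugation by $A$ preserves spectral radii on $\cH$. By Mostow rigidity it also preserves hyperbolic translation lengths. Therefore $L_{k}=L_{k'}$, and (\ref{L}) shows that each homothety class contains only finitely many of the $\tilde M_{k}$. This completes the proof of Theorem 1.

\section{Variants}

\subsection{A base which is not geometric}

Nothing in Sections 2 and 3 required $W$ to be a hyperbolic group. Take $\epsilon=0$ and $k=3$. Then
$$ N^{T}N-4I=\left(\begin{array}{ccc}5&3&0\\3&6&3\\0&3&6\end{array}\right), $$
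which is the Gram matrix of the independent vectors $(2,1,0)$, $(1,1,2)$ and $(-1,2,1)$. So Proposition 6 applies and gives another compact ERP manifold which is not locally homogeneous.

Here $W$ is the amalgamated product of
$$ \langle a_{1},b_{1},b_{2}\rangle\times\langle a_{3},b_{3}\rangle\qquad{\rm and}\qquad\langle a_{1},b_{1}\rangle\times\langle a_{2},a_{3},b_{3}\rangle $$
over $\langle a_{1},b_{1}\rangle\times\langle a_{3},b_{3}\rangle$, a product of two infinite dihedral groups. Each of the two pieces is virtually the product of a free group with $\bZ$, so the base is a graph manifold. Its fundamental group $\Gamma$ contains $\bZ^{2}$, so the base is not hyperbolic. Since $\Gamma$ is Zariski dense in $SL(V)$, it has no infinite solvable normal subgroup, and this excludes the other aspherical geometries. We have proved the following.

\begin{prop}
There is a compact ERP manifold which is fibred by co-associative tori over a closed graph manifold admitting no locally homogeneous metric.
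\end{prop}

We do not know which closed $3$-manifolds occur as bases in general. The bases in Theorem 1 all cover one hyperbolic orbifold.

\subsection{Bryant's example}

The obvious way to look for a hyperbolic base is to take $Y$ totally geodesic. Choose a complex structure on $V$ inducing the orientation opposite to $\mu$. The real $(1,1)$-forms then make up a subspace of signature $(3,1)$, and one sheet of its intersection with $\cQ$ is a hyperbolic $3$-space $Y$. The Gauss map identifies $Y$ with the Hermitian metrics of unit determinant. The resulting ERP manifold is Bryant's example $(\bC^{2}\rtimes SL(2,\bC))/SU(2)$.

This example is often said to have a compact quotient (see for instance \cite{kn:KL}, \cite{kn:Ba}). The following observation may be known to experts. We include it because it explains why our hyperbolic bases could not have been obtained in this simpler way.

\begin{prop}
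No discrete group of isometries acts cocompactly on Bryant's example.
\end{prop}

By Lemma 1, the linear part of an isometry preserves the space of Hermitian forms, so it is complex linear or antilinear. Hence the isometry group has finitely many components, and its identity component is $V\rtimes L$, where $L=\{A\in GL(2,\bC):\vert\det A\vert=1\}$.

Suppose that $\Delta$ is a cocompact lattice in $V\rtimes L$. The Levi factor $SL(2,\bC)$ has no compact factors, so $\Delta$ meets the radical $V\rtimes U(1)$ in a cocompact lattice (\cite{kn:R}, Chapter VIII). By Bieberbach's theorem $\Delta\cap V$ is a lattice in $V$. This lattice is preserved by the image $\Delta_{0}$ of $\Delta$ in $L$, and $L=K\Delta_{0}$ for some compact set $K$. So if $v$ is a non-zero lattice vector, its orbit $Lv=K\Delta_{0}v$ stays a positive distance from the origin. But $SL(2,\bC)$ acts transitively on the non-zero vectors of $\bC^{2}$, which is a contradiction.

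\subsection{Solitons}

Let $X=\sum x_{i}\,\partial/\partial x_{i}$ be the Euler vector field on $V$. On $Y\times V$ the Lie derivatives are $L_{X}\phi=2\,dh$ and $L_{X}g=2(g-g_{Y})$. So Proposition 1 gives
$$ \Delta_{\phi}\phi=d\tau=\frac32L_{X}\phi,\qquad{\rm Ric}+3g=\frac32L_{X}g. $$
The first equation says that $Y\times V$ is a steady soliton for the Laplacian flow, as Ball observed \cite{kn:Ba}. The second says that it is an expanding Ricci soliton. The vector field does not descend to the torus bundle. Theorem 1 therefore provides infinitely many complete solitons, of both kinds at once, which cover compact manifolds and whose isometry groups have orbits of codimension three.

\end{document}
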